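\documentclass{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\mm}{\mathbf m}
\newcommand{\bs}{\mathbf s}
\newcommand{\bu}{\mathbf u}
\newcommand{\be}{\mathbf e}
\newcommand{\ff}{\mathbf f}
\newcommand{\bX}{\mathbf X}

\title{Littlewood Identities and Middle Convolution for Elliptic Macdonald Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Venkateswaran's two-parameter vanishing integrals for Hall--Littlewood polynomials, and the Littlewood identity of Warnaar which is their limit, have coefficients that split into two products of Rogers--Szeg\H{o} polynomials. We explain this splitting and lift the Littlewood identity to the eigenfunctions of the elliptic Ruijsenaars operators. Our main theorem concerns sums of products of these eigenfunctions, evaluated on unions of geometric progressions: up to an explicit factor, such a sum is invariant under Katz's middle convolution. It follows that every convergent sum of rigid type is a product of elliptic gamma functions. We also obtain the $E_6$, $E_7$ and $E_8$ symmetries predicted for these sums by gauge theory, in all ranks, a symplectic integral with two free parameters, and an $n$-dimensional version of van de Bult's $F_4$ transformation.
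\end{abstract}

\maketitle

\section{Introduction}

We begin with two expansions in Schur functions, named after Cauchy and Littlewood.
\begin{theorem}\label{classical}
Write $\nu^2=(\nu_1,\nu_1,\nu_2,\nu_2,\dots)$. Then
\[
\sum_\lambda s_\lambda(x)s_\lambda(y)=\prod_{i,j}\frac1{1-x_iy_j},\qquad
\sum_\nu s_{\nu^2}(x)=\prod_{i<j}\frac1{1-x_ix_j}.
\]
\end{theorem}
The second is the large rank form of a vanishing integral: the average of $s_\lambda$ over $Sp(2n)$ is $1$ if $\lambda=\nu^2$, and $0$ otherwise. Rains and Vazirani \cite{RV} extended such integrals to Macdonald polynomials. Venkateswaran \cite{V} treated the Hall--Littlewood case by residues. She inserted two parameters $\alpha,\beta$, and recovered Warnaar's Littlewood identity \cite{W} in the limit. Up to a monomial, the coefficients in both results are built from
\begin{equation}\label{RS}
\prod_i H_{m_{2i}(\lambda)}(\alpha\beta)\cdot\prod_i H_{m_{2i+1}(\lambda)}(\beta/\alpha),
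\end{equation}
where $H_m$ is a Rogers--Szeg\H{o} polynomial and $m_j(\lambda)$ is the multiplicity of $j$ in $\lambda$.

This subject has since grown to include bounded Littlewood identities \cite{RW}, branching rules \cite{LRW}, and identities for elliptic interpolation functions \cite{R1,R2}. We take up two further questions. Why does \eqref{RS} separate into a function of $\alpha\beta$ and a function of $\beta/\alpha$? And does the theory reach the top of the family of orthogonal functions, the eigenfunctions $\psi_\lambda$ of the elliptic Ruijsenaars operators? These \emph{elliptic Macdonald polynomials} \cite{LNS} have no known product formula for their norms and no branching rule, so the usual proofs are unavailable.

The two questions have one answer. Each factor in \eqref{RS} is a limit of a value of $\psi_\lambda$ itself, at a union of geometric progressions of ratio $t$, or \emph{strings}. The natural object is therefore the sum
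\[
Z(X_1,\dots,X_k)=(\text{explicit factor})\sum_\lambda
\frac{\psi_\lambda(X_1)\cdots\psi_\lambda(X_k)}
{\|\psi_\lambda\|^2\,\psi_\lambda(t^{(N-1)/2},\dots,t^{(1-N)/2})^{k-2}},
\]
where each $X_i$ is a set of $N$ points divided into strings. Regard the centres and lengths of the strings as the eigenvalues and multiplicities of the local monodromies of a local system on a sphere with $k$ punctures. Our main result, Theorem \ref{main}, says that $Z$ is invariant under Katz's middle convolution \cite{K}, up to explicit elliptic gamma functions. In particular it relates sums in $N$ variables to sums in $N-1$ variables. We deduce the following.
\begin{enumerate}
\item Every convergent sum of rigid type is a product (Theorem \ref{rigid}). The hypergeometric family in Simpson's list \cite{S} gives a Cauchy identity. His even and odd families give an elliptic Littlewood identity (Theorem \ref{littlewood}), of which Warnaar's is a limit. His extra case gives a cubic identity.
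\item Four infinite families of sums are invariant under the Weyl groups of $D_4$, $E_6$, $E_7$ and $E_8$ (Corollary \ref{exceptional}).
\item A symplectic average of $\psi_\lambda$ with two free parameters is a product of two values of $\psi_\lambda$, divided by a third (Corollary \ref{symplectic}).
\item Van de Bult's $F_4$ transformation of a univariate elliptic hypergeometric integral \cite{vdB} extends to every dimension (Corollary \ref{triality}).
\end{enumerate}

The sums $Z$ come from physics. Gadde, Rastelli, Razamat and Yan \cite{GRRY2} for $p=0$, and Gaiotto, Rastelli and Razamat \cite{GRR} in general, proposed them as the superconformal indices of Gaiotto's theories \cite{G}. Combined with expected dualities \cite{BTX,CD,GR}, this proposal predicts the product formulas and symmetries above, and cases were tested by series expansion. For $p=q=0$ and for $q=t$ there are geometric models \cite{BFN,A} which account for some of them. At the elliptic level, the closest theorems we know are van de Bult's, which is the case $N=2$, and the commutativity of the $Q$-operators proved by Rains and Rosengren \cite{RR}, which corresponds to the Cauchy identity.

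Our proof borrows three ideas. The first is Gaiotto's exchange of a puncture for a chain of simple punctures \cite{G}, which was inverted in the first nontrivial case in \cite{GRRY1}. The second is the separation chain of Kuznetsov, Mangazeev and Sklyanin \cite{KMS}, which our integral transform resembles. The third is the residue method of \cite{V}. We use it to prove a Hall--Littlewood vanishing integral which shows that the transform is injective. After the transform, middle convolution becomes a change of integration variables.

Identities involving $\psi_\lambda$ are proved as identities of series in $p$ and $q$, with the sum over $\lambda$ converging absolutely in each coefficient. We do not prove that $Z$ converges for numerical $p\ne0$. Corollary \ref{triality} is an identity of holomorphic functions.

Section 2 fixes notation and gives the estimates we need. Section 3 contains the Hall--Littlewood integral, and Section 4 an integral Pieri rule. We prove the main theorem in Section 5 and the product formulas in Section 6. Section 7 treats the symmetries and the symplectic integral, and Section 8 returns to \eqref{RS}.

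\section{Background and Notation}

Fix $0<t<1$ and put $\tau=\sqrt t$. A \emph{series} is a formal sum $\sum_{l\ge0}\sum_{j\ge j_l}f_{lj}p^lq^j$, whose coefficients are numbers or functions. Sums, integrals and limits of series are taken coefficient by coefficient. Let
\[
\theta(z)=\prod_{i\ge0}(1-p^iz)(1-p^{i+1}/z),\qquad
\Gamma(z)=\prod_{i,j\ge0}\frac{1-p^{i+1}q^{j+1}/z}{1-p^iq^jz},\qquad
\Gamma^\circ(z)=(1-z)\Gamma(z).
\]
Then $\Gamma(qz)=\theta(z)\Gamma(z)$ and $\Gamma(z)\Gamma(pq/z)=1$. Also, $\Gamma^\circ(z)$ lies in $\mathbb Z[z^{\pm1}][[p,q]]$ and has constant term $1$. A sign $\pm$ in an argument denotes the product over both choices. If $V=\sum n_ww$ is an integer combination of monomials, we put $\Gamma[V]=\prod\Gamma(w)^{n_w}$, except that the monomial $w=1$ contributes $\Gamma^\circ(1)^{n_1}$. We define $\Gamma^\circ[V]$ similarly.

An alphabet of size $n$ is written $Y=y_1+\dots+y_n$, with $Y^*=\sum y_i^{-1}$ and $\det Y=\prod y_i$. Put
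\[
h(X,Y)=\tau(XY^*+X^*Y).
\]
For $|d|=1$, we write $\int_{\det Y=d}F\,d\mu(Y)$ for the average of $\frac1{n!}F(Y)\,\Gamma[1-(1+t)YY^*]$ over the \emph{slice} $\{|y_i|=1,\ \det Y=d\}$. Haar measure on a full torus is denoted $dT$.

Let $[m]=\tau^{m-1}+\tau^{m-3}+\dots+\tau^{1-m}$. We call $a[m]$ the string with centre $a$ and length $m$. For an alphabet $X=\sum_ja_j[m_j]$, with a given division into strings, put
\[
K(X)=\prod_{j,j'}\ \prod_{l=1}^{\min(m_j,m_{j'})}\Gamma\big(\tau^{|m_j-m_{j'}|+2l}a_j/a_{j'}\big).
\]
Free variables count as strings of length one, so for them $K(Y)=\Gamma[tYY^*]$.

The Ruijsenaars operators \cite{Ru1} in $N$ variables are
\[
D_r=\sum_{|I|=r}A_I(X)\,T_I,\qquad
A_I(X)=\prod_{i\in I,\,j\notin I}\frac{\theta(tx_i/x_j)}{\theta(x_i/x_j)}\qquad(1\le r\le N),
\]
where $T_I$ multiplies $x_i$ by $q$ for $i\in I$. They commute. At $p=0$ their eigenfunctions are the Macdonald polynomials $P_\lambda=P_\lambda(X;q,t)$ \cite{M}, indexed by integer vectors $\lambda_1\ge\dots\ge\lambda_N$. We recall the following from \cite{LNS}. There is a unique joint eigenfunction
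\[
\psi_\lambda=P_\lambda+\sum_{l\ge1}p^l\psi_\lambda^{(l)}
\]
in which each $\psi^{(l)}_\lambda$ is a finite $\mathbb C(q)$-linear combination of the $P_\nu$ with $\nu\ne\lambda$. It is homogeneous of degree $|\lambda|$, and $\psi_{\lambda+1^N}(X)=\det X\cdot\psi_\lambda(X)$. We expand it at $q=0$ and put $\Psi_\lambda(X)=K(X)\psi_\lambda(X)$. From now on $\lambda$ runs over the vectors with $\lambda_N=0$, unless we say otherwise. On every slice we have the orthogonality relation
\begin{equation}\label{orth}
\int\Psi_\lambda(Y)\Psi_\nu(Y^*)\,d\mu(Y)=\delta_{\lambda\nu}\,\cN_\lambda .
\end{equation}

Call a family of numerical series $f_\lambda$ \emph{tame} if the coefficient of $p^lq^j$ vanishes for $j<-C_l$, with $C_l$ independent of $\lambda$, and is bounded by a polynomial in $\lambda_1$ for each fixed $l,j$. For series of Laurent polynomials we ask the same, uniformly over all monomials. We also ask that the exponents occurring with $p^l$ lie within distance $C_l$ of the convex hull of $S_N\lambda$. Put $\rho=(N-1,N-3,\dots,1-N)$.

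\begin{lemma}\label{tame}
The families $\psi_\lambda$, $\cN_\lambda^{\pm1}$ and $\big(\tau^{\lambda\cdot\rho}\psi_\lambda([N])\big)^{\pm1}$ are tame.
\end{lemma}

\begin{proof}
The tableau formula \cite[VI.7]{M} writes $P_\lambda$ as a sum of polynomially many terms. Each coefficient is a product of a bounded number of factors $(q^at^b;q)_\infty^{\pm1}$, with $a,b\ge0$ not both zero. So $P_\lambda$ is tame. By the torus scalar product, the coefficient of $P_\nu$ in a tame symmetric family is then tame, uniformly in $\nu$. It vanishes unless $\nu$ lies in the convex hull of the exponents.

Let $e_r(\lambda)=\lambda_{N-r+1}+\dots+\lambda_N$. If $f_\lambda$ is tame and symmetric, so is $q^{-e_r(\lambda)}D_rf_\lambda$. Indeed, at each order in $p$, the shift $T_I$ contributes a power of $q$ with exponent at least $e_r(\lambda)-C$, and exact division by the Vandermonde determinant preserves polynomial bounds.

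At $p=0$ the eigenvalue $\varepsilon_r(\nu)$ of $D_r$ on $P_\nu$ is a sum of $\binom Nr$ terms $q^at^b$, with $b$ bounded, and the least $a$ is $e_r(\nu)$. For $\nu\ne\lambda$ choose $r$ with $e_r(\nu)\ne e_r(\lambda)$. Then $q^{e_r(\lambda)}/(\varepsilon_r(\lambda)-\varepsilon_r(\nu))$ is a power series in $q$, and each of its coefficients is bounded independently of $\lambda,\nu$. Write $D_r=\sum p^lD_r^{(l)}$, and let $\sum p^lE_r^{(l)}$ be the eigenvalue on $\psi_\lambda$. Then
\[
(\varepsilon_r(\lambda)-D_r^{(0)})\psi_\lambda^{(l)}=\sum_{i=1}^l(D_r^{(i)}-E_r^{(i)})\psi_\lambda^{(l-i)}.
\]
By induction on $l$, the coefficient of $P_\lambda$ shows that $q^{-e_r(\lambda)}E_r^{(l)}$ is tame, and the other coefficients show that $\psi_\lambda^{(l)}$ is tame.

It follows that $\cN_\lambda$ and $\tau^{\lambda\cdot\rho}\psi_\lambda([N])$ are tame. At $p=0$ both are power series in $q$. Their constant terms take finitely many values, all nonzero, by \cite[Theorem 3.1]{V} and \cite[III.2, Example 1]{M}. So their inverses are tame.
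\end{proof}

\begin{lemma}\label{complete}
Let $F$ be a series of smooth symmetric functions on a slice. Then, with uniform convergence,
\[
F(X)=\sum_\lambda\frac{\Psi_\lambda(X^*)}{\cN_\lambda}\int F\,\Psi_\lambda\,d\mu .
\]
\end{lemma}

\begin{proof}
Invert the expansion of the $\psi_\lambda$ in the $P_\nu$. This expresses the monomial symmetric function $m_\nu$ through the $\psi_\lambda$, and at order $p^l$ only those with $\lambda_1\le\nu_1+C'_l$ occur. So by \eqref{orth} the lemma holds for $F=K(X)m_\nu(X^*)$. By Lemma \ref{tame}, the sum of the absolute values of its terms is bounded by a polynomial in $\nu_1$. The Fourier coefficients of a general $F/K$ decay faster than any power, so we may sum over $\nu$.
\end{proof}

A \emph{datum} of rank $N$ is a list $\bX=(X_1,\dots,X_k)$ of alphabets $X_i=\sum_ja_{ij}[m_{ij}]$ of size $N$, with $|a_{ij}|=1$ and $\prod_i\det X_i=1$. Its \emph{type} is the array $\mm=(m_{ij})$. Following \cite{GRR}, we define
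\begin{equation}\label{Z}
Z(\bX)=\frac1{\Gamma(t)}\sum_\lambda\frac{\Psi_\lambda(X_1)\cdots\Psi_\lambda(X_k)}{\cN_\lambda\,\Psi_\lambda([N])^{k-2}} .
\end{equation}
For $N=1$ we have $Z=1$. Let $L$ be the lattice of integer arrays $\bs=(s_{ij})$, of the same shape as $\mm$, whose rows have a common sum $|\bs|$. Put
\[
(\bs,\bs')=\sum_{i,j}s_{ij}s'_{ij}-(k-2)|\bs||\bs'|,\qquad a^{\bs}=\prod_{i,j}a_{ij}^{s_{ij}}.
\]
This is the root lattice of a star-shaped graph \cite{CB}. By homogeneity, $Z$ depends on the centres only through the character $\bs\mapsto a^{\bs}$ of $L$. A \emph{subtype} is an $\bs\in L$, different from $0$ and $\mm$, with $0\le s_{ij}\le m_{ij}$. We call $\bX$ \emph{convergent} if
\[
(\bs,\mm-\bs)<0\quad\text{for every subtype }\bs,
\]
and \emph{rigid} if $(\mm,\mm)=2$.

\begin{lemma}\label{conv}
Let $\bX$ be convergent, and let $\Pi_i$ be the convex hull of the permutations of the vector $\log|X_i|$. Then
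\[
\sum_\lambda\frac{\psi_\lambda(Y_1)\cdots\psi_\lambda(Y_k)}{\cN_\lambda\,\psi_\lambda([N])^{k-2}}
\]
converges absolutely and uniformly when each $\log|Y_i|$ is close enough to $\Pi_i$.
\end{lemma}

\begin{proof}
Let $\sigma_i(s)$ be the sum of the $s$ largest exponents of $\tau$ in $X_i$. By Lemma \ref{tame}, for $\log|Y_i|\in\Pi_i$ each coefficient of the summand is bounded by a polynomial in $\lambda_1$ times
\[
\prod_{s=1}^{N-1}\tau^{(\lambda_s-\lambda_{s+1})\Delta_s},\qquad\Delta_s=(k-2)s(N-s)-\sum_i\sigma_i(s).
\]
The $u$ largest exponents in $[m]$ add up to $u(m-u)$. Hence $\Delta_s$ is the minimum of $-(\bs,\mm-\bs)$ over the subtypes with $|\bs|=s$, so $\Delta_s\ge1$. The resulting geometric decay persists near the $\Pi_i$.
\end{proof}

\section{A Hall--Littlewood Vanishing Integral}

As in \cite{V}, let
\[
R_\lambda(Y)=\sum_{w\in S_n}w\Big(y^\lambda\prod_{i<j}\frac{1-ty_j/y_i}{1-y_j/y_i}\Big),
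\]
a positive multiple of the Hall--Littlewood polynomial $P_\lambda(Y;0,t)$.

\begin{theorem}\label{HL}
Let $\lambda_1\ge\dots\ge\lambda_{r+1}$ be any integers, $m_0$ of which are zero. Let $B=b_1+\dots+b_r$ with $|b_l|=1$. Then
\[
\frac{\prod_{l,l'}(1-tb_l/b_{l'})}{(r+1)!}\int R_\lambda(Y)\,
\frac{\prod_{i\ne j}(1-y_i/y_j)}{\prod_{i,l}(1-\tau y_i/b_l)(1-\tau b_l/y_i)}\,dT
\]
vanishes if $m_0=0$. Otherwise it equals $\tau^{\sum|\lambda_i|}\frac{1-t^{m_0}}{1-t}R_{\lambda^-}(B)$, where $\lambda^-$ is $\lambda$ with one zero deleted.
\end{theorem}

\begin{proof}
Call the expression $I(\lambda;B)$. We use induction on $r$, the case $r=0$ being clear. For $\lambda=0$ the result follows from the Cauchy identity, the orthogonality of Schur functions, and $R_{0^n}=\prod_{i\le n}(1-t^i)/(1-t)$. Otherwise, after inverting all variables if necessary, we may assume $\lambda_1>0$. We may also assume that the $b_l$ are distinct.

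By symmetry we can replace $R_\lambda(Y)\prod_{i\ne j}(1-y_i/y_j)/(r+1)!$ by $y^\lambda\prod_{i<j}(1-ty_j/y_i)(1-y_i/y_j)$. There is then no pole at $y_1=0$. At the pole $y_1=\tau b_l$, the factors $(1-ty_j/y_1)(1-y_1/y_j)$ cancel the denominators that join $y_j$ to $b_l$. So
\[
I(\lambda;B)=\sum_l(\tau b_l)^{\lambda_1}\prod_{l'\ne l}\frac{1-tb_{l'}/b_l}{1-b_{l'}/b_l}\;I\big((\lambda_2,\dots,\lambda_{r+1});B-b_l\big).
\]
Apart from the factor $\tau^{\lambda_1}$, this is the recursion obtained by sorting the terms of $R_{\lambda^-}(B)$ according to $w(1)$.
\end{proof}

We now define the transform. For $c=(c_1,\dots,c_r)$ on the unit torus, and $B$ of size $r$ with $\det B=c_1\cdots c_r$, let $M(c;B)=1$ if $r=1$. For $r>1$ let
\begin{equation}\label{tail}
M(c;B)=\int_{\det U=c_1\cdots c_{r-1}}M(c_1,\dots,c_{r-1};U)\,\Gamma[h(U,B)]\,d\mu(U),
\end{equation}
where $U$ has size $r-1$. Put
\[
(\cT F)(c)=\int_{\det B=c_1\cdots c_r}M(c;B)F(B)\,d\mu(B).
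\]
For $|w|=1$ we clearly have
\begin{equation}\label{scale}
M(wc;wB)=M(1/c;B^*)=M(c;B).
\end{equation}

\begin{corollary}\label{inj}
On each slice, $\cT$ is injective on series of smooth symmetric functions.
\end{corollary}

\begin{proof}
The kernel $M\,d\mu$ is a power series in $p$ and $q$. By considering the lexicographically first nonzero coefficient of $F$, we may therefore assume $p=q=0$. The transform is a composition of the maps
\[
F\longmapsto\int_{\det Y=c\det B}\Gamma[h(B,Y)]F(Y)\,d\mu(Y),
\]
each of which lowers the size of the alphabet by one. Take $F=KR_\lambda$. The Fourier coefficient of $c^l$ in the image is computed by Theorem \ref{HL}, applied to $\lambda-(l,\dots,l)$. It vanishes unless $l$ is a part of $\lambda$. In that case it is a positive multiple of $K(B)R_\nu(B)$, where $\nu$ is $\lambda$ with one part $l$ deleted.

So $\cT(KR_\lambda)$ is a combination, with positive coefficients, of the monomials $c^{w\lambda}$, $w\in S_r$. For different $\lambda$ with $\lambda_r=0$, these functions have disjoint Fourier supports on the slice. Since $F/K$ has a uniformly convergent expansion in the $R_\lambda$, the result follows.
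\end{proof}

\section{An Integral Pieri Rule}

The next proposition is the familiar consequence of Ruijsenaars's kernel identity; compare \cite{RR}, where $pq/t$ plays the role of our $t$.

\begin{proposition}\label{Q}
For $|c|=1$ there are series $\kappa_\lambda(c)$ such that, for $X$ on the unit torus,
\[
\kappa_\lambda(c)\Psi_\lambda(X)=\int_{\det Y=c\det X}\Gamma[h(X,Y)]\,\Psi_\lambda(Y)\,d\mu(Y).
\]
\end{proposition}

\begin{proof}
Take first $q<1$ real and close to $1$, and expand only in $p$. The kernel identity \cite{Ru2,KN} states that $\prod_{i,j=1}^N\Gamma(ux_iz_j)/\Gamma(usx_iz_j)$ has the same image under $D_r$ in the $x$ and in the $z$ variables, when the operators are taken with parameter $s$ in place of $t$. For $u=\tau$, $s=pq/t$ and $z_j=1/y_j$, this product is $\Gamma[h(X,Y)]$. From $\Gamma(qz)=\theta(z)\Gamma(z)$ we see that the operator with parameter $pq/t$ is $KD_rK^{-1}$. So $\mathcal K=\Gamma[h(X,Y)]/K(X)K(Y)$ satisfies $D_r(X)\mathcal K=D_r(Y^*)\mathcal K$.

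Let $\omega=\Gamma[1-(1-t)YY^*]$, and let $Qf(X)$ be the average of $\mathcal Kf\omega/N!$ over $\det Y=c\det X$. The shift $T_I$ carries $A_I(Y^*)\omega(Y)$ to $A_I(Y)\omega(Y)$. These functions are holomorphic near the torus, so for $q$ close to $1$ we can move the contour. Hence $Q$ commutes with every $D_r$.

Choose $\kappa_\lambda$ so that $Q\psi_\lambda-\kappa_\lambda\psi_\lambda$ has no component along $P_\lambda$. Its first nonzero coefficient in $p$ would be a joint eigenfunction of the Macdonald operators with the eigenvalues of $P_\lambda$. It would then be orthogonal to all Macdonald polynomials, which is impossible. So $Q\psi_\lambda=\kappa_\lambda\psi_\lambda$. Each coefficient in $p$ of this identity is meromorphic in $|q|<1$, and we may expand at $q=0$.
\end{proof}

We want to specialize part of $X$ to a string. This pinches the contour, and we first compute the effect at the Hall--Littlewood level. For a symmetric Laurent polynomial $f$ in $n$ variables, and alphabets $U,V$ with $|u|<1<|v|$, let $J_n(U,V,d;f)$ be the average over $\det Y=d$ of
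\[
\frac{f(Y)\prod_{i\ne j}(1-y_i/y_j)}{n!\,\prod_j\prod_{u\in U}(1-u/y_j)\prod_{v\in V}(1-y_j/v)} .
\]

\begin{lemma}\label{pinch}
The function $J_n$ is rational. Its denominator divides the product of the factors $1-u/v$, $1-u_{i_1}\cdots u_{i_n}/d$ and $1-d/(v_{i_1}\cdots v_{i_n})$, where $i_1<\dots<i_n$. For $n\ge2$,
\[
(1-u_0/v_0)\,J_n(U+u_0,V+v_0,d;f)\Big|_{u_0=v_0=z}
=\frac{J_{n-1}\big(U,V,d/z;f(\,\cdot\,+z)\big)}{\prod_{u\in U}(1-u/z)\prod_{v\in V}(1-z/v)} .
\]
\end{lemma}

\begin{proof}
When $f$ is a character, Weyl's integration formula identifies $J_n$ with the multigraded Hilbert series of a module of $SL_n$-covariants of vectors and covectors. This module is finitely generated over the invariants, which are generated by contractions and determinants. The first two assertions follow.

For the last, take $|z|=1$, $z^2\ne d$, $u_0=\eta z$ and $v_0=z/\eta$, and let $\eta\uparrow1$. By partial fractions,
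\[
\frac{\prod_{i<j}(y_i-y_j)}{\prod_j(1-u_0/y_j)}=\sum_j\frac{g_j(Y)}{1-u_0/y_j},
\]
where $|g_j|$ is the modulus of the Vandermonde determinant of $Y-y_j$. The integrand contains $1-\eta^2$ times the squared modulus of this sum. The $n$ diagonal terms are Poisson kernels, which concentrate at $y_j=z$. The cross terms contribute $O((1-\eta)\log^2(1-\eta))$. This proves the formula on a Zariski dense set, and hence identically.
\end{proof}

For $m\ge0$, and for $B$ of size $r\le N$, put
\[
K_m(B)=\Gamma\big[t+t^2+\dots+t^m+\tau^{m+1}(B+B^*)\big]K(B),\qquad
\Phi_\lambda(B)=\frac{K_{N-r}(B)\,\psi_\lambda([N-r]+B)}{\Psi_\lambda([N])} .
\]
Thus $\Phi_\lambda(\emptyset)=1$. If $B$ consists of strings of length at most $m+1$, the definition of $K$ gives
\begin{equation}\label{Km}
K_m(B)=K([m]+B)\prod_b\Gamma(\tau b^{\pm1}),
\end{equation}
where $b$ runs over the centres of the strings of length exactly $m+1$.

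\begin{theorem}\label{pieri}
Let $B$ be an alphabet of size $r<N$ on the unit torus, and let $B'$ have size $r+1$. Then
\[
\kappa_\lambda(c)\Phi_\lambda(B)=\int_{\det B'=c\det B}\Gamma[h(B,B')]\,\Phi_\lambda(B')\,d\mu(B').
\]
Consequently, for $1\le r\le N$,
\begin{equation}\label{sep}
(\cT\Phi_\lambda)(c_1,\dots,c_r)=\kappa_\lambda(c_1)\cdots\kappa_\lambda(c_r).
\end{equation}
\end{theorem}

\begin{proof}
Put $m=N-r$. Proposition \ref{Q} says that $\kappa_\lambda(c)\psi_\lambda(X)$ is the average of $\Gamma[E]\psi_\lambda(Y)/N!$, where
\[
E=1-(\tau X-Y)(\tau X^*-Y^*).
\]
Each coefficient of this average is $\prod_{i,j}(1-tx_i/x_j)$ times an integral $J_N$. Here $u_i=\tau x_i$, $v_i=x_i/\tau$, and $f$ is a Laurent polynomial in $X$ and $Y$. So we have an identity of rational functions of $X$.

Set $x_i=\tau^{2i-1-m}$ for $i\le m$, and let the other variables be a generic $B$. The only denominators of $J_N$ that vanish are $1-u_i/v_{i+1}=1-tx_i/x_{i+1}$, $i<m$, and the prefactor cancels them. We may therefore apply Lemma \ref{pinch} $m-1$ times. The effect is to substitute $Y=[m-1]+B'$, to omit the factors $1-w$ with $w=1$, and to replace $N!$ by $(r+1)!$. Since $\tau[m]-[m-1]=\tau^m$, we now have
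\begin{align*}
E&=1-(\tau^m+\tau B-B')(\tau^m+\tau B^*-B'^*),\\
\Gamma[E]&=\frac{K_{m-1}(B')}{K_m(B)}\,\Gamma\big[h(B,B')+1-(1+t)B'B'^*\big].
\end{align*}
The remaining parameters $u$ are $\tau^m$ and $\tau b$, and the remaining $v$ are $\tau^{-m}$ and $b/\tau$. They lie on the correct sides of the unit circle, so the remaining $J_{r+1}$ is the stated integral. Iterating from $B=\emptyset$ gives \eqref{sep}.
\end{proof}

The important point is that $\cT$ does not depend on $N$. The case $r=0$ of the theorem reads $\kappa_\lambda(c)=\Phi_\lambda(c)/\Gamma(t)$. Proposition \ref{Q} and Lemma \ref{complete} then give the Cauchy identity: for $N\ge2$,
\begin{equation}\label{cauchy}
Z\big(X,\ a_1[N-1]+a_2,\ Y\big)=\prod_{i,j}\Gamma\big(\tau(a_1x_iy_j)^{\pm1}\big).
\end{equation}

\section{Middle Convolution}

Number the strings of a datum so that $m_{i1}\ge m_{ij}$ for all $i,j$. Let $\be\in L$ have a $1$ in the first position of each row and zeros elsewhere, so that $(\be,\be)=2$. Put
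\[
\delta=(\mm,\be)=\sum_im_{i1}-(k-2)N,\qquad w=a^{\be}=\prod_ia_{i1}.
\]
For $\delta\in\{0,1\}$, define a datum $\bX'$ of rank $N-\delta$ in two steps. Replace each string $a_{i1}[m_{i1}]$ by $w^{-1}a_{i1}[m_{i1}-\delta]$, discarding empty strings. Then multiply the first alphabet by $w^{k-2}$. The new type is $\mm-\delta\be$, and the new character is $\bs\mapsto a^{\bs-(\bs,\be)\be}$. This reflection is the effect of middle convolution on local monodromy \cite{K,CB}.

\begin{theorem}\label{main}
Let $\bX$ be a convergent datum of rank $N\ge2$. Then $\delta\le1$. If $\delta=0$, then $Z(\bX)=Z(\bX')$. If $\delta=1$, then $\bX'$ is convergent and
\[
Z(\bX)=Z(\bX')\;\Gamma(\tau w^{\pm1})\prod_{\substack{i,\ j>1\\ m_{ij}=m_{i1}}}\Gamma\big(\tau(wa_{ij}/a_{i1})^{\pm1}\big).
\]
\end{theorem}

\begin{proof}
Convergence gives $\delta-2=(\be,\mm-\be)<0$. Suppose $\delta=1$, and write $\mm-\be=\bs+\bu$ as a sum of two of its subtypes. Since $(\bs,\be)+(\bu,\be)=-1$, we may assume $(\bs,\be)\ge0$. Then $(\bs,\bu)=(\bs,\mm-\bs)-(\bs,\be)<0$, so $\bX'$ is convergent.

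We first prove the transformed identity. For a list $c$ on the unit torus with $w^N\prod c_i=1$, put
\[
S_N(w;c)=\sum_\lambda\frac{w^{|\lambda|}\,\Psi_\lambda([N])^2}{\cN_\lambda}\prod_i\kappa_\lambda(c_i).
\]

\begin{claim}\label{cl1}
If $c$ has $2N-\delta$ entries, then $S_N(w;c)=\Gamma(\tau w^{\pm1})^\delta\,S_{N-\delta}(w^{-1};wc)$.
\end{claim}

For lists $c',c''$ of length $N$, equations \eqref{sep} and \eqref{scale} give
\begin{align}
\Psi_\lambda([N])\prod\kappa_\lambda(c'_i)&=\int M(c';Y)\,\Gamma[h(1,Y)]\,\Psi_\lambda(Y)\,d\mu(Y),\label{left}\\
w^{|\lambda|}\Psi_\lambda([N])\prod\kappa_\lambda(c''_i)&=\int M\big(\tfrac1{wc''};Y\big)\,\Gamma[h(w^{-1},Y)]\,\Psi_\lambda(Y^*)\,d\mu(Y).\label{right}
\end{align}
Here and below, the slice of integration is the one on which $M$ is defined. If $\delta=0$, write $c=(c',c'')$. The two slices agree, and Lemma \ref{complete} gives
\[
S_N(w;c)=\int M(c';Y)\,M\big(\tfrac1{wc''};Y\big)\,\Gamma[h(1+w^{-1},Y)]\,d\mu(Y).
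\]
Replacing $(w,c)$ by $(w^{-1},wc)$ and $Y$ by $wY$ leaves this integral unchanged, as required.

If $\delta=1$, write $c=(c',c_0,c'')$, with $c'$ and $c''$ of length $N-1$. Let $U,V$ have size $N-1$. In place of \eqref{right} we have
\[
w^{|\lambda|}\Psi_\lambda([N])\prod\kappa_\lambda(c''_i)=\int M\big(\tfrac1{wc''};V\big)\,\Psi_\lambda\big((w^{-1}+V)^*\big)\,d\mu(V).
\]
Use \eqref{left} for $(c',c_0)$, and apply Lemma \ref{complete} at the point $X=w^{-1}+V$. Expanding $M(c',c_0;X)$ by \eqref{tail}, we get
\begin{multline}\label{double}
S_N(w;c)=\Gamma(\tau w^{\pm1})\iint M(c';U)\,M\big(\tfrac1{wc''};V\big)\\
\times\Gamma\big[h(w^{-1},U)+h(U,V)+h(1,V)\big]\,d\mu(U)\,d\mu(V).
\end{multline}
Now work in rank $N-1$. Use \eqref{left} for $wc'$, Proposition \ref{Q} for $wc_0$, and \eqref{right} for $(w^{-1},wc'')$. Lemma \ref{complete} gives
\[
S_{N-1}(w^{-1};wc)=\iint M(wc';U)\,M\big(\tfrac1{c''};V\big)\,\Gamma\big[h(1,U)+h(U,V)+h(w,V)\big]\,d\mu(U)\,d\mu(V).
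\]
After $(U,V)\mapsto(wU,wV)$ this is the double integral in \eqref{double}, which proves the claim.

Next, for alphabets $B_i$ of size $N-m_{i1}$ with $w^N\prod\det B_i=1$, put
\[
F_N(w;B_1,\dots,B_k)=\sum_\lambda\frac{w^{|\lambda|}\,\Psi_\lambda([N])^2}{\cN_\lambda}\prod_i\Phi_\lambda(B_i).
\]

\begin{claim}\label{cl2}
For $B_i$ on the unit torus,
\[
F_N(w;B_1,\dots,B_k)=\Gamma(\tau w^{\pm1})^\delta\,F_{N-\delta}(w^{-1};wB_1,\dots,wB_k).
\]
\end{claim}

By Lemma \ref{conv}, applied to $\bX$ and $\bX'$, both sides converge uniformly near the torus. Apply $\cT$ term by term in each nonempty $B_i$. The sizes of the $B_i$ add up to $2N-\delta$, and each is at most $N-1$. So by \eqref{sep} and \eqref{scale}, the two sides become the two sides of Claim \ref{cl1}. The claim follows from Corollary \ref{inj}, used for one alphabet at a time.

Finally, write $X_i=a_{i1}([m_{i1}]+B_i^0)$. Divide Claim \ref{cl2} by $\prod K(B_i)=\prod K(wB_i)$. Move $\log|B_i|$ along the segment from $0$ to $\log|B_i^0|$, keeping the determinants fixed. By Lemma \ref{conv}, the sums on both sides remain holomorphic. So do the remaining gamma factors, because the strings in $B_i^0$ have length at most $m_{i1}$. The identity therefore holds at $B_i=B_i^0$. Multiply it by $\prod K(B_i^0)/\Gamma(t)$. By \eqref{Km}, the left side becomes $Z(\bX)$. The right side becomes $\Gamma(\tau w^{\pm1})^\delta Z(\bX')$, with an additional factor $\Gamma(\tau(wa_{ij}/a_{i1})^{\pm1})$ for each $j>1$ such that $m_{ij}=m_{i1}-\delta+1$.
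\end{proof}

\section{Littlewood Identities}

\begin{theorem}\label{rigid}
If $\bX$ is convergent and rigid, then
\[
Z(\bX)=\prod_{\bs}\Gamma(\tau a^{\bs}),
\]
where $\bs$ runs over the subtypes with $(\bs,\bs)=2$ and $(\bs,\mm)=1$.
\end{theorem}

\begin{proof}
We use induction on $N$; for $N=1$ both sides equal $1$. For $N\ge2$ we have $2=(\mm,\mm)\le N\delta$. Hence $\delta=1$, and $\bX'$ is convergent and rigid.

The subtypes in the product come in pairs $\{\bs,\bu\}$, with $\bs+\bu=\mm$, $(\bs,\bu)=-1$ and $a^{\bs}a^{\bu}=1$. Since $(\bs,\be)+(\bu,\be)=1$, there is exactly one way to label a pair so that $(\bs,\be)\ge1$.

Suppose $|\bs|=1$. Then $(\bs,\be)\ge1$ says that $\bs$ differs from $\be$ in at most one row, and $(\bs,\mm)=1$ says that it selects a longest string in that row. These pairs give exactly the gamma factors in Theorem \ref{main}.

Suppose $|\bs|\ge2$. Choose a subtype $\ff\le\bs$ with $|\ff|=1$ which agrees with $\be$ in every row where $s_{i1}>0$. If $\ff$ selects $j>1$ in row $i$, then $s_{ij}>s_{i1}$ and $u_{ij}<u_{i1}$. So $(\bs-\bu,\ff)\ge(\bs-\bu,\be)+2$ unless $\ff=\be$. On the other hand,
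\[
0>(\bs-\ff,\bu+\ff)=(\bs-\bu,\ff)-3,\qquad(\bs-\bu,\be)=2(\bs,\be)-1\ge1.
\]
Thus $\ff=\be$, $(\bs,\be)=1$ and $(\bu,\be)=0$. It follows that $\{\bs-\be,\bu\}$ is a pair for $\bX'$, with the same monomial $a^{\bu}$.

Conversely, label a pair $\{\bs',\bu\}$ for $\bX'$ so that $(\bu,\be)\ge0$. Then $0>(\bs'+\be,\bu)=(\bu,\be)-1$, so $(\bu,\be)=0$ and the pair comes from $\{\bs'+\be,\bu\}$. The pairs with $|\bs|\ge2$ therefore contribute $Z(\bX')$.
\end{proof}

We will need some convergent types. Write $m^l$ for $l$ strings of length $m$. To \emph{split} a string of length $n$ is to replace it by strings of lengths $n-1$ and $1$.

\begin{lemma}\label{split}
Consider a type whose rows are $(N/l_i)^{l_i}$, possibly together with further rows $1^N$, where $\sum1/l_i=k-2$. Splitting one string in one of the rows $(N/l_i)^{l_i}$ gives a convergent type.
\end{lemma}

\begin{proof}
Before splitting, a subtype with $|\bs|=s$ satisfies $\sum_js_{ij}(m_{ij}-s_{ij})\le s(N-s)/l_i$, with equality only if all $s_{ij}=s/l_i$. The further rows contribute zero. So $(\bs,\mm-\bs)\le0$, and equality forces $0<s_{ij}<m_{ij}$ in the row to be split. Splitting replaces a term $u(n-u)$ by $u(n-1-u)$ or by $(u-1)(n-u)$. This never increases it, and decreases it when $0<u<n$.
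\end{proof}

\begin{theorem}\label{littlewood}
Let $N\ge3$ and $X=x_1+\dots+x_N$. Put
\[
\begin{array}{llll}
A=a_1[n]+a_2[n],&B=b_1[n]+b_2[n-1]+b_3,&(\alpha,\beta)=(a_1b_1,\,a_2b_1)&\text{if }N=2n,\\[2pt]
A=a_1[n+1]+a_2[n],&B=b_1[n]+b_2[n]+b_3,&(\alpha,\beta)=(a_1b_1,\,a_1b_2)&\text{if }N=2n+1,
\end{array}
\]
and $v=a_1a_2b_1b_2$. If $(X,A,B)$ is a datum, then
\[
\frac1{\Gamma(t)}\sum_\lambda\frac{\Psi_\lambda(A)\Psi_\lambda(B)}{\cN_\lambda\Psi_\lambda([N])}\,\Psi_\lambda(X)
=\prod_{i<j}\Gamma\big(\tau(vx_ix_j)^{\pm1}\big)\prod_i\Gamma\big(\tau(\alpha x_i)^{\pm1}\big)\Gamma\big(\tau(\beta x_i)^{\pm1}\big).
\]
\end{theorem}

\begin{proof}
The even types converge by Lemma \ref{split}. The odd types are their middle convolutions, so they converge too. For $N=3$ the identity is \eqref{cauchy}, since $vx_1x_2=(a_1b_3x_3)^{-1}$.

For $N\ge4$, apply Theorem \ref{main} to the strings with centres $x_N,a_1,b_1$, so that $w=\alpha x_N$. In both parities the explicit factor is
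\[
\Gamma\big(\tau(\beta x_N)^{\pm1}\big)\prod_{i\le N}\Gamma\big(\tau(\alpha x_i)^{\pm1}\big).
\]
The datum $\bX'$ has the form in the theorem, with variables $wx_1,\dots,wx_{N-1}$. Its parameters are $v'=v/w^2$ and $\{\alpha',\beta'\}=\{\beta/w,\ a_2b_2\}$. Since $wa_2b_2=vx_N$, the induction hypothesis supplies all the remaining factors.
\end{proof}

Apart from rows consisting of a single string, one finds all convergent rigid types by running Theorem \ref{main} backwards from $N=1$. They are the types of \eqref{cauchy} and Theorem \ref{littlewood}, together with $(1^6;\,4,2;\,2^3)$ and $(2,1^4;\,3^2;\,2^3)$. For the first of these two, Theorem \ref{rigid} is the cubic identity
\[
Z\big(X,\ a_1[4]+a_2[2],\ (b_1+b_2+b_3)[2]\big)
=\prod_{i<j<l}\Gamma(\tau a_1^2a_2b_1b_2b_3\,x_ix_jx_l)\prod_{i,r}\Gamma\big(\tau(a_1b_rx_i)^{\pm1}\big).
\]

\section{Special Cases}

We first obtain the symmetries predicted in \cite{GRRY2} for $n=1$, and in \cite{GR} for general $n$.

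\begin{corollary}\label{exceptional}
For each $n\ge1$ and each type below, $Z$ is invariant under the indicated Weyl group, acting on the character $a$ of $L$.
\[
\begin{array}{ll}
(n^2;\ n^2;\ n^2;\ n,n-1,1)&W(D_4)\\
(n^3;\ n^3;\ n^2,n-1,1)&W(E_6)\\
((2n)^2;\ n^4;\ n^3,n-1,1)&W(E_7)\\
((3n)^2;\ (2n)^3;\ n^5,n-1,1)&W(E_8)
\end{array}
\]
\end{corollary}

\begin{proof}
These types converge by Lemma \ref{split}, and they have $\delta=0$. So Theorem \ref{main} gives invariance under the reflection in $\be$. Let $\epsilon_{ij}$ denote the unit arrays. Exchanging two adjacent unsplit strings in a row is the reflection in $\epsilon_{i,j+1}-\epsilon_{ij}$, and it visibly preserves $Z$. These vectors and $\be$ have the Gram matrix of a star-shaped Dynkin diagram. Its legs have lengths $(1,1,1)$, $(2,2,1)$, $(1,3,2)$ and $(1,2,4)$, respectively.
\end{proof}

In \cite{V} the Littlewood identity is a limit of an integral. Here we go the other way, and obtain an integral as a residue of the Littlewood identity. Put $A_a=a[n]+a^{-1}[n]$.

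\begin{corollary}\label{symplectic}
Let $N=2n$ and $|a|=|b|=1$. Then
\[
\frac{\Gamma(t)^n}{2^nn!\,\Gamma^\circ(1)^n}\int\psi_\lambda(x_1^{\pm1},\dots,x_n^{\pm1})
\prod_{i<j}\frac{\Gamma(tx_i^{\pm1}x_j^{\pm1})}{\Gamma(x_i^{\pm1}x_j^{\pm1})}
\prod_i\frac{\Gamma(\tau a^{\pm1}b^{\pm1}x_i^{\pm1})}{\Gamma(x_i^{\pm2})}\,dT
=\frac{\Psi_\lambda(A_a)\Psi_\lambda(A_b)}{\Psi_\lambda([2n])}.
\]
\end{corollary}

\begin{proof}
For $n=1$ this follows from \eqref{cauchy} and \eqref{orth}. For $n\ge2$ put
\[
B_{b,v}=b[n]+vb^{-1}[n-1]+b^{-1}v^{1-n},\qquad u=\tau v,
\]
and write $\Lambda^2Y=\sum_{i<j}y_iy_j$ and $S^2Y=\sum_{i\le j}y_iy_j$. Theorem \ref{littlewood} and \eqref{orth} give
\begin{equation}\label{coef}
\int_{SU(2n)}\frac{F_u(Y)\,dY}{\prod_{i<j}(1-uy_iy_j)}=\frac{\Psi_\lambda(A_a)\Psi_\lambda(B_{b,v})}{\Gamma(t)\Psi_\lambda([2n])},
\end{equation}
where $dY$ is Haar measure and
\[
F_u=\Gamma^\circ[1-YY^*+u\Lambda^2Y]\;\Gamma\big[tu^{-1}\Lambda^2Y^*+\tau(a+a^{-1})(bY+b^{-1}Y^*)\big]\,\psi_\lambda(Y^*).
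\]
This identity extends from $|u|=\tau$ to $t<|u|<1$, and $F_u$ is smooth at $u=1$. We multiply by $1-u^n$ and let $u\uparrow1$.

By Theorem \ref{classical}, on $SU(2n)$ we have $(1-u^n)/\prod(1-uy_iy_j)=\sum_{\nu_n=0}u^{|\nu|}s_{\nu^2}$. The classical vanishing integral then shows that the left side of \eqref{coef} tends to the average of $F_1$ over $Sp(2n)$. On that group $Y=Y^*$, and the first factor of $F_1$ is $\Gamma^\circ[1-S^2Y]$. By Weyl's integration formula, the limit is $\Gamma^\circ(1)$ times the left side of the corollary.

At $u=1$ the points of $B_{b,v}$ are those of $A_b$. The arguments of the gamma functions in $K(B_{b,v})$ become those in $K(A_b)$, together with $t$ and $u^n$. So $(1-u^n)K(B_{b,v})$ tends to $\Gamma^\circ(1)\Gamma(t)K(A_b)$, and the result follows.
\end{proof}

At $p=0$ the weight is the Koornwinder density with parameters $\tau a^{\pm1}b^{\pm1}$. The normalized average of $P_\lambda$ against it is $P_\lambda(A_a)P_\lambda(A_b)/P_\lambda([2n])$.

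The next identity involves no eigenfunctions. For $n=1$ it was conjectured in \cite{GPRR} and proved in \cite{vdB}. For general $n$ it expresses the triality of the $Sp(2n)$ gauge theory with one antisymmetric and four fundamental hypermultiplets.

\begin{corollary}\label{triality}
Let $p,q,t=\tau^2$ be complex numbers with $|p|,|q|<1$ and $|pq|<|t|<1$. Let $a,b,c,d,v$ have modulus one. Then
\[
\int\prod_{1\le i<j\le n}\frac{\Gamma(\tau v^{\pm1}x_i^{\pm1}x_j^{\pm1})}{\Gamma(x_i^{\pm1}x_j^{\pm1})\Gamma(tx_i^{\pm1}x_j^{\pm1})}
\prod_{i=1}^n\frac{\Gamma(\tau a^{\pm1}b^{\pm1}x_i^{\pm1})\,\Gamma(\tau c^{\pm1}d^{\pm1}x_i^{\pm1})}{\Gamma(x_i^{\pm2})\Gamma(tx_i^{\pm2})}\,dT
\]
is a symmetric function of $a,b,c,d$.
\end{corollary}

\begin{proof}
Take first $0<t<1$, and expand in $p$ and $q$. Substitute Corollary \ref{symplectic} for $\Psi_\lambda(A_a)\Psi_\lambda(A_b)/\Psi_\lambda([2n])$ in the sum $Z(A_a,A_b,A_c,B_{d,v})$. By Lemma \ref{conv} we may sum under the integral sign. This produces $Z(X,A_c,B_{d,v})/K(X)$ with $X=\sum(x_i+x_i^{-1})$. We evaluate it by Theorem \ref{littlewood}, or by \eqref{cauchy} if $n=1$. The result is the displayed integral, up to a factor independent of $a,b,c,d$.

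The sum is symmetric in $a,b,c$, and the integral is symmetric in $c,d$. This proves the assertion for the Taylor series in $p,q$. The integral is holomorphic in $(p,q,\tau)$ on the stated connected domain, so the assertion holds throughout it.
\end{proof}

\section{Limit $t\rightarrow0$}

We finish by computing the termwise limit of Theorem \ref{littlewood} that accounts for \eqref{RS}. Nothing above depends on this section. Take $p=0$, $N=2n$, and
\[
a_1=\alpha,\quad a_2=\beta,\quad b_1=\tau^{-1},\quad b_2=(\alpha\beta)^{-1},\quad b_3=\tau^n/(\alpha\beta\det X).
\]
As $\tau\to0$, the points of $A$ separate by size into $n$ pairs. The points of $B$ separate into a single point, then $n-1$ pairs, then another single point. So the leading terms of $P_\lambda(A)$ and $P_\lambda(B)$ are products of polynomials in two variables, namely
\[
P_{(r,s)}(y,z;q,0)=y^rz^sH_{r-s}(z/y),\qquad H_m(z)=\sum_{i=0}^m\frac{(q;q)_m}{(q;q)_i(q;q)_{m-i}}z^i .
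\]
The alphabet $A$ pairs $\lambda_{2i-1}$ with $\lambda_{2i}$, while $B$ pairs $\lambda_{2i}$ with $\lambda_{2i+1}$. The powers of $\tau$ cancel against $P_\lambda([N])$.

Write $d_j=\lambda_j-\lambda_{j+1}$. Then $\cN_\lambda$ tends to $\prod_{j<N}(q;q)_{d_j}$, and
\[
K(B)\longrightarrow\frac1{(\det X;q)_\infty(\alpha\beta\det X;q)_\infty}=\sum_{m\ge0}\frac{H_m(\alpha\beta)}{(q;q)_m}(\det X)^m .
\]
This factor removes the restriction $\lambda_N=0$, and the other factors $K$ tend to $1$. We arrive at
\[
\sum_{l(\lambda)\le2n}P_\lambda(X;q,0)\prod_{i=1}^n
\frac{\alpha^{d_{2i-1}}H_{d_{2i-1}}(\beta/\alpha)\,H_{d_{2i}}(\alpha\beta)}{(q;q)_{d_{2i-1}}(q;q)_{d_{2i}}}
=\prod_{i<j}\frac1{(x_ix_j;q)_\infty}\prod_i\frac1{(\alpha x_i;q)_\infty(\beta x_i;q)_\infty}.
\]
Since $d_j=m_j(\lambda')$, Macdonald's involution \cite[VI.5]{M} turns this into Warnaar's identity \cite[Theorem 7.4]{V}, with $(t,\alpha,\beta)$ there equal to $(q,-\alpha,-\beta)$. The two products in \eqref{RS} are thus the limits of $\psi_\lambda(B)$ and $\psi_\lambda(A)$.

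\end{document}
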